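\documentclass{amsart}

\usepackage{amssymb,amsmath,esint}
\usepackage[colorlinks,linktocpage]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}

\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}

\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\vv}{\mathfrak{v}}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Ad}{Ad}

\makeatletter
\let\c@equation\c@thm
\makeatother
\numberwithin{equation}{section}

\title[Ricci curvature, orbit growth, and nilpotency]{Nonnegative Ricci curvature, orbit growth, and a sharp dimension formula for nilpotent groups}
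\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Gamma$ be a finitely generated, torsion-free, nonabelian nilpotent group whose $d$-th lower central quotient has rank $r_d$. We prove that $\Gamma$ embeds in the fundamental group of an open $n$-manifold with $\Ric\ge0$ and sublinear diameter growth if and only if $n\ge 2+\sum_d(2d-1)^2r_d$. In particular, such a manifold has virtually abelian fundamental group when $n\le 12$. This is optimal and answers a question of Navarro, Pan and Zhu. We also find the sharp upper bound for the orbit growth of these manifolds in terms of $n$ and the rank of $\pi_1$.
\end{abstract}

\maketitle

\section{Introduction}

A basic difference between Ricci and sectional curvature is seen in the fundamental groups of open (complete and noncompact) manifolds. When $\sec\ge0$, the group is virtually abelian \cite{CG72}. When $\Ric\ge0$, its finitely generated subgroups are virtually nilpotent \cite{Milnor,Gromov}, and Wei \cite{Wei} realized every finitely generated torsion-free nilpotent group with $\Ric>0$; see also \cite{Wilking}. Wei's manifolds have \emph{sublinear diameter growth}: the extrinsic diameter of $\partial B_r(p)$ is $o(r)$. They also have large dimension. We determine how large the dimension of such a manifold has to be.

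The problem is one about orbit growth. Let $\Gamma=\pi_1(M,p)$ act on the universal cover $(\widetilde M,\tilde p)$, and put
$$\Gamma(R)=\{\gamma\in\Gamma\mid d(\tilde p,\gamma\tilde p)\le R\}.$$
Volume comparison gives $\#\Gamma(R)\le CR^{n-1}$ \cite{Anderson}. Pan and Ye \cite{PY} proved rigidity theorems near this bound, and showed that the growth order can depend on the scale even when $\Gamma=\mathbb Z$. Pan \cite{Pan26} related the nilpotency step to the Hausdorff dimension of limit orbits. Building on this, Navarro, Pan and Zhu obtained the strongest dimension bound so far.

\begin{thm}\cite{NPZ26}\label{thm:NPZ}
Let $M^n$ be an open manifold with $\Ric\ge0$ and sublinear diameter growth. If $\pi_1(M)$ contains a torsion-free nilpotent group of rank $b$ and step $s\ge2$, then $n\ge 4s(s-1)+b+1$.
\end{thm}

For the integral Heisenberg group this reads $n\ge12$. They gave an example of dimension $13$ and asked whether dimension $12$ can occur.

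Our first main result gives the exact dimension for every group. For a finitely generated torsion-free nilpotent group $\Gamma$ with lower central series $\Gamma=\Gamma_1\supseteq\Gamma_2\supseteq\cdots$, we write
$$r_d=\mathrm{rank}(\Gamma_d/\Gamma_{d+1}),\qquad \nu(\Gamma)=\sum_{d\ge1}(2d-1)^2r_d.$$

\begin{mainthm}\label{thm:A}
Let $\Gamma$ be a finitely generated, torsion-free, nonabelian nilpotent group.\\
(1) Let $M^n$ be an open manifold with $\Ric\ge0$ and sublinear diameter growth. If $\pi_1(M)$ contains $\Gamma$, then $n\ge\nu(\Gamma)+2$.\\
(2) For every $n\ge\nu(\Gamma)+2$, there is an open $n$-manifold with $\Ric>0$, sublinear diameter growth, and fundamental group $\Gamma$.
\end{mainthm}

A group of step $s\ge2$ has $r_1\ge2$ and $r_2,\dots,r_s\ge1$, with equality for the filiform groups. This gives the following.

\begin{cor}\label{cor:step}
Among open manifolds with $\Ric\ge0$ and sublinear diameter growth, the least dimension in which $\pi_1$ contains a torsion-free nilpotent group of step $s\ge2$ is
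$$3+\tfrac13s(4s^2-1).$$
In particular, $\pi_1$ is virtually abelian if $n\le12$, and this fails for $n=13$.
\end{cor}

\begin{rems}
We comment on Theorem \ref{thm:A}.\\
(1) The bound can be written as $n\ge b+2+4\sum_d d(d-1)r_d$, so every layer of $\Gamma$ contributes. The least dimension is cubic in the step, whereas Theorem \ref{thm:NPZ} is quadratic. For $s=2,3,4$ the least dimensions are $13,38,87$, against the earlier lower bounds $12,29,54$.\\
(2) The case $n=\nu(\Gamma)+1$ is invisible to the dimension estimate for asymptotic cones. For the Heisenberg group, the candidate cone is the product of $\mathbb R^2$ and a Grushin halfplane, and it is an $\mathrm{RCD}(0,12)$ space \cite{NPZ26}. To exclude this case, we need an estimate on $M$ itself whose errors are summable over all scales.\\
(3) Navarro, Pan and Zhu also ask whether Theorem \ref{thm:NPZ} holds without the diameter assumption. We do not answer that question here.
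\end{rems}

The second main result is a sharp bound for orbit growth. As in \cite{PY}, $\Gamma$ has \emph{stable orbit growth of order $l$} if $\#\Gamma(R)/R^l$ stays between two positive constants for $R\ge1$.

\begin{mainthm}\label{thm:B}
Let $M^n$ be an open manifold with $\Ric\ge0$ and sublinear diameter growth, and let $b$ be the Hirsch length of $\Gamma=\pi_1(M)$.\\
(1) There is $C$ such that for all $R\ge1$,
$$\#\Gamma(R)\le CR^{\,l(b,n)},\qquad l(b,n)=\tfrac12\Big(b+\sqrt{b(n-1)}\Big).$$
(2) If $b\ge1$ and $n\ge b+5$, then every $l\in[b,l(b,n)]$ is the stable orbit growth order of such a manifold with $\Gamma=\mathbb Z^b$.
\end{mainthm}

Part (1) has no loss in the exponent and does not assume stable growth. For example, the manifolds of \cite[Theorem D]{PY}, whose growth order oscillates between $\alpha$ and $\beta$, must have $n\ge1+(2\beta-1)^2$. For $b=1$, the exponent agrees with the bound for $\mathbb R$-orbits in limit spaces in \cite[Theorem B]{NPZ26}.

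The proofs are guided by the model $dr^2+f^2ds_q^2+g_r$, where $g_r$ is a metric on a nilmanifold. Suppose that the directions normal to $\partial_r$ scale like $r^{\lambda_1},\dots,r^{\lambda_{n-1}}$. Then $\Ric(\partial_r,\partial_r)\ge0$ says that $\sum_i(2\lambda_i-1)^2\le n-1$, while the group law forces the exponents of the $d$-th layer to be at most $1-d$ on average. This suggests $n\ge\nu(\Gamma)+1$.

On a general $M$, we replace $r$ by a reparametrized harmonic function $\rho$ that satisfies an exact Riccati inequality. Related level set integrals appear in Colding's monotonicity formulas \cite{Colding}. We replace $g_r$ by the Gram matrix of a coclosed Maurer--Cartan form. The model inequality then holds at the scale $2^j$ up to an error $\sqrt{\epsilon_j}$, where $\epsilon_j$ is the relative diameter of the level sets of $\rho$. The key step is that near equality forces $\epsilon_j$ to decay geometrically, so the errors are absorbed by the deficit in the inequality. For this step we use the segment inequality along a flow, in the manner of Colding--Naber \cite{CN} and Kapovitch--Wilking \cite{KW}. If $n=\nu(\Gamma)+1$, the deficits are summable and the harmonic $1$-forms of the first layer become parallel, which is incompatible with a nonzero commutator.

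\tableofcontents

\section{Preliminaries}

The constants $C,c>0$ may depend on $(M,p)$ and on fixed parameters, but never on the scale. We write $f\asymp g$ when $cg\le f\le Cg$.

\subsection{Analytic estimates}
We use freely Bishop--Gromov comparison, the Cheng--Yau gradient estimate, and the mean value and Poincar\'e inequalities on balls. We also need the following standard facts; see \cite{CC96} for (1), \cite{Jiang,CC96} for (2), and \cite{KW} for (3).

\begin{lem}\label{lem:std}
Let $M^n$ be complete with $\Ric\ge0$, and write $B_r=B_r(x)$.\\
(1) If $f\ge0$ and $[y,z]$ denotes a minimal geodesic, then
$$\int_{B_r\times B_r}\int_{[y,z]}f\le C(n)\,r\,\vol(B_r)\int_{B_{2r}}f.$$
(2) If $|\Delta f|\le1$ on $B_2$ and $\fint_{B_2}|\nabla f|^2\le1$, then
$$\sup_{B_1}|\nabla f|+\fint_{B_1}|\Hess f|^2\le C(n).$$
(3) If $f\ge0$ and $\pi:(\widetilde M,\tilde x)\to(M,x)$ is the universal cover, then
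$$c(n)\fint_{B_r(\tilde x)}f\circ\pi\le\fint_{B_r}f\le C(n)\fint_{B_{3r}(\tilde x)}f\circ\pi.$$
\end{lem}

\subsection{Sublinear diameter growth}

\begin{lem}\label{lem:cover}
Let $M$ be an open manifold with $\Ric\ge0$ and sublinear diameter growth. Then $M$ has a finite cover $\widehat M$ whose fundamental group is finitely generated, torsion-free and nilpotent. Moreover, $\widehat M$ either has sublinear diameter growth or is isometric to $\mathbb R\times K$ with $K$ closed.
\end{lem}

\begin{proof}
The group $\pi_1(M)$ is finitely generated \cite{Sormani}, so the cover exists by \cite{Milnor,Gromov}. Every $x\in M$ is within distance $o(d(p,x))$ of a fixed ray. Hence each asymptotic cone of $\widehat M$ is a finite union of rays from the base point. A one-dimensional Ricci limit space is a manifold, possibly with boundary \cite{Honda}. So the cone is a line, or a half-line based at its endpoint. If only half-lines occur, then $\widehat M$ has sublinear diameter growth. If a line occurs, then the proof of \cite[Theorem B]{PY} shows that either $\widehat M=\mathbb R\times K$ with $K$ closed, or some asymptotic cone properly contains a line. The latter has been excluded.
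\end{proof}

From here to the end of the proof of Proposition \ref{prop:main}, $M^n$ has $\Ric\ge0$ and sublinear diameter growth, and $\Gamma=\pi_1(M,p)$ is nontrivial, finitely generated, torsion-free and nilpotent of step $s$.

\begin{lem}\label{lem:escape}
There is an integer $C$ such that $\Gamma(2R)\subseteq\Gamma(R)^C$ for all large $R$.
\end{lem}

\begin{proof}
By \cite[Proposition 3.2]{NPZ24} (see also \cite[Section 2.2]{NPZ26}), the escape rate of $M$ is less than $1/2$. This means that for some $\lambda<1$, every $\gamma$ of large length $\ell$ has a minimal representing loop inside $B_{\lambda\ell/2}(p)$. Cut this loop into arcs of length at most $(1-\lambda)\ell/2$ and join their endpoints to $p$. This writes $\gamma$ as a product of boundedly many elements of length at most $(1+\lambda)\ell/2$. Now iterate.
\end{proof}

\subsection{Nilpotent groups}
Let $N$ be the simply connected nilpotent Lie group containing $\Gamma$ as a lattice \cite{Rag}. Its Lie algebra has lower central series $\nn=\nn_1\supset\cdots\supset\nn_{s+1}=0$, with $\dim\nn_d/\nn_{d+1}=r_d$. Let $\vv_d\subseteq\nn^*$ be the annihilator of $\nn_{d+1}$. On each $\nn_d/\nn_{d+1}$ we fix a Euclidean unit ball $U_d$ and a Lebesgue measure $|\cdot|$.

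Let $K_R\subset\nn$ be the convex hull of all brackets $[Y_1,[Y_2,\dots,Y_k]]$ with $1\le k\le s$ and $Y_i\in\log\Gamma(R)$. Similar bodies are used to describe balls in nilpotent groups in \cite{BT}. Let $K_R^d$ be the image of $K_R\cap\nn_d$ in $\nn_d/\nn_{d+1}$.

\begin{lem}\label{lem:body}
For large $R$, the set $K_R$ is a symmetric convex body, and the following hold.\\
(1) $[K_R,K_R]\subseteq CK_R$ and $K_{2R}\subseteq CK_R$.\\
(2) $K_R^d\supseteq cR^dU_d$.\\
(3) $\#\Gamma(R)\le C\prod_d|K_R^d|$.
\end{lem}

\begin{proof}
The first inclusion in (1) is the Jacobi identity. The second follows from it, Lemma \ref{lem:escape}, and the Baker--Campbell--Hausdorff formula. For each generator $\gamma$ of $\Gamma$, we have $cR\log\gamma\in K_R$, and the brackets of length $d$ in these vectors span $\nn_d/\nn_{d+1}$. This gives (2), and shows that $K_R$ contains a fixed neighborhood of $0$. Since $\log\Gamma$ lies in a lattice of $\nn$ \cite{Rag}, the number $\#\Gamma(R)$ is at most a constant times the volume of $K_R$. By John's theorem, this volume is comparable to $\prod_d|K_R^d|$.
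\end{proof}

We choose a Euclidean norm $|\cdot|_R$ on $\nn$ whose unit ball is comparable to $K_R$. By Lemma \ref{lem:body}(1), the structure constants in an orthonormal basis are bounded independently of $R$.

\section{A radial function}

We write $|x|=d(p,x)$ and $V(r)=\vol\,B_r(p)$.

\begin{prop}\label{prop:rho}
There are a proper continuous function $\rho:M\to[0,\infty)$, of class $C^2$ on $\{\rho>0\}$, and a positive $C^1$ function $W$ on $(0,\infty)$ with the following properties. Put
$$a=|\nabla\rho|,\qquad\mu=W(\rho)\,\vol,\qquad m=-W'/W.$$
(1) $\dv(W(\rho)\nabla\rho)=0$, that is, $\Delta\rho=m(\rho)a^2$. Moreover, $\rho_*(a^2\mu)=\rho_*(a^4\mu)=dr$.\\
(2) $0\le m(r)\le n/r$, and for every nonnegative $\psi\in C_c^\infty(0,\infty)$,
\begin{equation}\label{eq:riccati}
\int\psi(\rho)|\Hess\rho|^2\,d\mu\le\int\psi'm\,dr.
\end{equation}
(3) Outside a compact set, $\rho\asymp|x|$, $a\le C$, and $W(\rho)\asymp|x|/V(|x|)$.\\
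(4) The function $D(r)=\sup_{r'\le r}\diam\{\rho=r'\}$ is $o(r)$. If $r$ is large and $\rho(x),\rho(y)\in[r/16,64r]$, then $d(x,y)\le C|\rho(x)-\rho(y)|+CD(Cr)$.
\end{prop}

\begin{proof}
Let $D_0(r)=\sup_{r'\le r}\diam\partial B_{r'}(p)=o(r)$. Moving along a minimal geodesic to $p$, we see that
\begin{equation}\label{eq:D0}
d(x,y)\le\big||x|-|y|\big|+D_0(r)\quad\text{for }|x|,|y|\le r.
\end{equation}

\emph{Step 1. A harmonic function.} By exhaustion, there is a positive harmonic function $u$ outside a small ball about $p$ that vanishes on its boundary. We extend it by zero. The Cheng--Yau estimate $|\nabla\log u|\le C/|x|$ shows that $u$ grows polynomially, and that $\max u\le(1+o(1))\min u$ on $\partial B_r(p)$. The maximum increases with $r$. Hence $u\to T=\sup u\in(0,\infty]$ at infinity, and $u:M\to[0,T)$ is proper. We normalize the flux of $u$ to be $1$, so that $u_*(|\nabla u|^2\vol)=dt$. In particular, $\int_A|\nabla u|^2\le\osc_Au$ for every set $A$.

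Let $g_j$ be the supremum of $2^{-j}V(2^j)|\nabla u|$ on $\{2^j\le|x|\le2^{j+1}\}$. The mean value inequality for the subharmonic function $|\nabla u|^2$, together with the last inequality and \eqref{eq:D0}, gives
$$g_j^2\le C_0\max\{g_{j-1},g_j,g_{j+1}\}.$$
If $g_j\ge2C_0$, then $\lfloor j/2\rfloor$ applications of this inequality produce an index $i\le 3j/2$ with $g_i$ doubly exponential in $j$. For large $j$ this contradicts $g_i\le C2^{Ci}$. Therefore
\begin{equation}\label{eq:gradu}
|\nabla u|\le C|x|/V(|x|)
\end{equation}
outside a compact set.

For $A=\{r\le|x|\le r+\ell\}$ with $\ell\le r$, we have $\vol(A)\le C\ell V(r)/r$ and
$$\ell=\int_A\langle\nabla u,\nabla|x|\rangle\le\vol(A)^{1/2}(\osc_Au)^{1/2}.$$
By the maximum principle, $\osc_Au$ is the maximum of $u$ on the outer sphere minus its minimum on the inner one. With \eqref{eq:gradu}, this yields
\begin{equation}\label{eq:growu}
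u(y)-u(x)\ge\frac r{V(r)}\big(c\ell-CD_0(2r)\big)\quad\text{if }|x|=r,\ |y|=r+\ell.
\end{equation}

\emph{Step 2. Reparametrization.} Define $W\ge0$ by $u_*(|\nabla u|^4\vol)=W(t)^2dt$. Integration by parts gives $(W^2)''=u_*(\Delta|\nabla u|^2\,\vol)\ge0$. Thus $W^2$ is convex, with locally absolutely continuous derivative. By \eqref{eq:gradu} and the linear lower bound for $V$, it is bounded near $T$. If $T<\infty$, then $r^2/V(r)\to0$ by \eqref{eq:growu}, so $W\to0$ at $T$. In both cases $W$ is nonincreasing, and hence positive.

Let $|x|=r$ be large. By \eqref{eq:growu}, the level set of $u$ through $x$ lies in $\{r/2\le|y|\le2r\}$, so $W(u(x))\le Cr/V(r)$. Next, let $I$ be the open interval from $u(x)$ to $\min_{\partial B_{2r}(p)}u$. Its length is at least $cr^2/V(r)$, and $u^{-1}(I)\subseteq B_{2r}(p)$. By monotonicity and the Cauchy--Schwarz inequality,
$$W(u(x))^2\ge\fint_IW^2\ge\frac{|I|}{\vol(u^{-1}(I))}\ge c\Big(\frac r{V(r)}\Big)^2.$$

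Now set $\rho=\int_0^udt/W(t)$, and regard $W$ as a function of $\rho$. Then $\nabla u=W(\rho)\nabla\rho$, and (1) follows from the definitions. The two bounds on $W$, with \eqref{eq:gradu} and \eqref{eq:growu}, give (3). With \eqref{eq:D0}, they also give the inequality in (4) with $D_0$ in place of $D$. In particular, $D(r)=o(r)$. Finally, a fixed ray from $p$ meets every level set of $\rho$, so each point with $|x|\le r$ is within $D(Cr)$ of this ray. Hence $D_0(r)\le4D(Cr)$, and (4) follows.

\emph{Step 3. The Riccati inequality.} We integrate Bochner's formula against $\varphi=\psi(\rho)W(\rho)$:
$$\int\psi(\rho)|\Hess\rho|^2d\mu\le-\frac12\int\langle\nabla\varphi,\nabla a^2\rangle\,d\vol+\int\Delta\rho\,\dv(\varphi\nabla\rho)\,d\vol.$$
By (1), the first term on the right is
$$\frac12\int(\psi'-m\psi)'(\rho)\,a^4\,d\mu=\frac12\int(\psi'-m\psi)'\,dr=0,$$
and the second is $\int(m\psi')(\rho)\,a^4\,d\mu=\int m\psi'\,dr$. This is \eqref{eq:riccati}. Since $|\Hess\rho|^2\ge m^2a^4/n$, it implies $m'\le-m^2/n$. Thus $m\le n/r$.
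\end{proof}

We fix an integer $L_0\ge6$ such that $2^{L_0}$ exceeds the constant in (4), and put
$$\epsilon_j=2^{-j}D(2^{j+L_0}).$$
Then $\epsilon_j\to0$, and $2^j\epsilon_j$ is nondecreasing. \emph{Working at scale $j$} means that $j$ is large, $R=2^j$, and distances, $\rho$ and $\mu$ have all been divided by $R$. Parts (1) and (2) above keep their form. We write
$$A_t=\{2^{-t}<\rho<2^{2+t}\},\qquad0\le t\le4.$$
On $A_4$, the measure $\mu$ is comparable to $\vol/\vol\,B_1(p)$, the functions $a$ and $\Delta\rho$ are bounded, and $\|\Hess\rho\|\le C$. Here and below, $\|\cdot\|$ is the $L^2(\mu)$ norm. Moreover, for $x,y\in A_4$ and small $\ell$,
\begin{equation}\label{eq:thin}
d(x,y)\le C(|\rho(x)-\rho(y)|+\epsilon_j),\qquad\mu(B_\ell(x))\le C\ell.
\end{equation}
The second inequality holds because the ball lies between two distance spheres that are $2\ell$ apart.

Let $\kappa$ be a standard mollifier on $\mathbb R$ of width $\epsilon_j$. For a function $f$, we define
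$$\bar f(r)=\int f\,\kappa(\rho-r)\,a^2\,d\mu.$$

\begin{lem}\label{lem:avg}
Let $t\le3$ and $f\in W^{1,2}(A_{t+1})$. Then
$$\|f-\bar f(\rho)\|_{A_t}\le C\epsilon_j\|\nabla f\|_{A_{t+1}},\qquad\|\bar f'\|_{L^2(\rho(A_t),dr)}\le\|\nabla f\|_{A_{t+1}}.$$
If $\int f\kappa(\rho-r)\,d\mu=0$ for all $r\in\rho(A_t)$, then $\|f\|_{A_t}\le C\epsilon_j\|\nabla f\|_{A_{t+1}}$.
\end{lem}

\begin{proof}
Write $\epsilon=\epsilon_j$. By \eqref{eq:thin}, the slab $\{|\rho-r|\le2\epsilon\}$ lies in a ball $B$ of radius $C\epsilon$ and measure at most $C\epsilon$. For $|r'-r|\le\epsilon$, the measure $\kappa(\rho-r')a^2\mu$ is a probability measure on $B$ with density at most $C/\epsilon$. The Poincar\'e inequality on $B$ therefore gives
$$\int_{\{|\rho-r|\le\epsilon\}}|f-\bar f(\rho)|^2d\mu\le C\epsilon^2\int_B|\nabla f|^2d\mu.$$
We sum over an $\epsilon$-net of values $r$; the balls have bounded overlap. The last assertion is proved in the same way, since $\kappa(\rho-r')\mu$ has mass at least $c$. The bound on $\bar f'$ follows from $\bar f'(r)=\int\kappa(\rho-r)\langle\nabla f,\nabla\rho\rangle\,d\mu$.
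\end{proof}

Since $\overline{a^2}=1$ by Proposition \ref{prop:rho}(1), we obtain
\begin{equation}\label{eq:a}
\|a^2-1\|_{A_3}\le C\epsilon_j\|\nabla a^2\|_{A_4}\le C\epsilon_j.
\end{equation}

\section{Harmonic coframes}

In this section we work at scale $j$, and $\nn$ carries the norm $|\cdot|_R$. Let $\mathfrak a_d$ be the orthogonal complement of $\nn_{d+1}$ in $\nn_d$. Choose an orthonormal basis $X_1,\dots,X_b$ with $X_\alpha\in\mathfrak a_{d(\alpha)}$ and $d(\alpha)$ nondecreasing.

A $\Gamma$-equivariant map $\Phi$ from an invariant open subset of $\widetilde M$ to $N$ defines a form $\theta=\Phi^{-1}d\Phi=\sum\theta_\alpha X_\alpha$ on $M$. For $\xi\in\nn^*$, put $\theta_\xi=\xi\circ\theta$. With $y=\log\Phi$, we have
\begin{gather}
d\theta_\xi=-\sum_{\alpha<\beta}\xi([X_\alpha,X_\beta])\,\theta_\alpha\wedge\theta_\beta,\label{eq:MC}\\
dy=\theta+\tfrac12[y,\theta]+\tfrac1{12}[y,[y,\theta]]+\cdots.\label{eq:dy}
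\end{gather}

\begin{lem}\label{lem:frame}
There is a smooth equivariant map $\Phi:\pi^{-1}(A_3)\to N$ such that:\\
(1) $|\theta|\le C$ and $\|\nabla\theta\|\le C$ on $A_3$, and $|\log\Phi(x)|\le C(\ell)$ if $d(x,\tilde p)\le\ell$;\\
(2) $\dv\theta_\alpha=0$, and $\int\psi(\rho)\,\theta_\alpha(\nabla\rho)\,d\mu=0$ for all $\psi\in C_c(\rho(A_3))$.
\end{lem}

\begin{proof}
We start with a Lipschitz map. A finitely supported probability measure $\sigma$ on $N$ has a unique barycenter $g$, defined by $\int\log(g^{-1}h)\,d\sigma(h)=0$; compare \cite{BK}. Indeed, we can solve for $\log g$ modulo $\nn_2,\nn_3,\dots$ in turn, and the solution is a polynomial in the moments of $\sigma$. The barycenter is equivariant. On measures supported in a bounded set, it is Lipschitz in the total variation, with a constant independent of $R$.

Choose $\ell_0$ with $A_4\subseteq B_{\ell_0}(p)$, and a $1$-Lipschitz function $\varphi\ge0$ that equals $1$ on $[0,\ell_0+1]$ and $0$ beyond $\ell_0+2$. Let $\Phi(x)$ be the barycenter of the normalization of $\sum_\gamma\varphi(d(x,\gamma\tilde p))\,\delta_\gamma$. If $d(x,\tilde p)\le\ell_0$, this sum has mass at least $\#\Gamma(R)$ and is supported in $\Gamma(CR)$. We have $\#\Gamma(CR)\le C\#\Gamma(R)$ by volume comparison, and $\log\Gamma(CR)\subseteq CK_R$ by Lemma \ref{lem:body}. Thus $|\theta|\le C$ on $A_4$, and $\log\Phi$ is bounded on bounded sets.

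We now correct one layer at a time. Put $t_d=4-d/s$. Suppose that these two bounds hold over $A_{t_{d-1}}$, and that the layers below $d$ are smooth and satisfy (1) and (2) there. Let $\theta^d$ be the $\mathfrak a_d$-component of $\theta$. Choose $f:A_{t_{d-1}}\to\mathfrak a_d$ minimizing $\int|\theta^d+df|^2d\vol$, and replace $\Phi$ by $\Phi\exp f$. The lower layers are unchanged, and $\theta^d$ becomes $\theta^d+df$. The new $\theta^d$ is bounded in $L^2$, and it is orthogonal to the differentials of all Lipschitz functions. This gives (2).

By \eqref{eq:dy}, the $\mathfrak a_d$-component $y^d$ of the new $y$ satisfies
$$dy^d=\theta^d+\sum_{d(\alpha)<d}p_\alpha\theta_\alpha,$$
where the $p_\alpha$ are polynomials in the lower components of $y$. So $\Delta y^d$ is smooth, and bounded on bounded sets. Lemma \ref{lem:std}(2) and (3), applied to balls of a fixed small radius, show that $\theta^d$ satisfies (1) on a neighborhood of $A_{t_d}$ of definite size. Hence $|df|\le C$ there. By \eqref{eq:thin}, after subtracting a constant, $|f|\le C$ on $A_{t_d}$. Therefore the higher layers and $\log\Phi$ remain bounded, and the induction continues.
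\end{proof}

We put $G_{\alpha\beta}=\langle\theta_\alpha,\theta_\beta\rangle$ and $\zeta_\alpha=\theta_\alpha(\nabla\rho)$, and view $G$ and $\bar G$ as quadratic forms on $\nn^*$. By Lemmas \ref{lem:avg} and \ref{lem:frame}, $\bar G$ is bounded in $W^{1,2}(1/4,16)$ and
\begin{equation}\label{eq:small}
\|G-\bar G(\rho)\|_{A_2}+\|\zeta\|_{A_2}\le C\epsilon_j.
\end{equation}

\begin{lem}\label{lem:var}
For $\psi\in W^{1,2}_0(1/4,16)$,
$$\Big|2\int\psi(\rho)\Hess\rho(\theta_\alpha,\theta_\beta)\,d\mu+\int\psi\,\bar G_{\alpha\beta}'\,dr\Big|\le C\epsilon_j\|\psi\|_{W^{1,2}}.$$
\end{lem}

\begin{proof}
We identify forms with vector fields. Differentiating $\zeta_\alpha$ along $\theta_\beta$ and symmetrizing, we obtain
\begin{multline*}
2\Hess\rho(\theta_\alpha,\theta_\beta)+\langle\nabla G_{\alpha\beta},\nabla\rho\rangle\\
=\dv(\zeta_\alpha\theta_\beta+\zeta_\beta\theta_\alpha)-d\theta_\alpha(\theta_\beta,\nabla\rho)-d\theta_\beta(\theta_\alpha,\nabla\rho).
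\end{multline*}
Integrate against $\psi(\rho)\mu$. The divergence contributes $-2\int(\psi'-m\psi)(\rho)\,\zeta_\alpha\zeta_\beta\,d\mu$. By \eqref{eq:MC}, the last two terms are bounded by $C|\zeta|$. The second term on the left contributes $-\int\psi'(\rho)G_{\alpha\beta}\,a^2d\mu$. Now use \eqref{eq:small}, together with $|\zeta|\le Ca$ and $\rho_*(a^2\mu)=dr$.
\end{proof}

\begin{lem}\label{lem:nondeg}
For large $j$, the eigenvalues of $\bar G(r)$ lie in $[c,C]$ for all $r\in[1/2,8]$.
\end{lem}

\begin{proof}
The upper bound is clear. Suppose that the lower bound fails. Then along a sequence of scales there are unit covectors $\xi\in\vv_d$ such that the minimum of $q_j=\bar G(\xi,\xi)$ on $[1/2,8]$ tends to $0$. We take $d$ as small as possible. A subsequence of $q_j$ converges uniformly, and weakly in $W^{1,2}$, to a function $q$ that has a zero. By Lemma \ref{lem:var}, \eqref{eq:a} and \eqref{eq:small},
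$$\Big|\int\psi q'\,dr\Big|\le C\Big(\int\psi^2q^2\,dr\Big)^{1/2}$$
for all test functions $\psi$. So $q'=kq$ with $k\in L^2$, and $q\equiv0$. Hence $\|\theta_\xi\|_{A_2}\to0$.

By \eqref{eq:MC}, $d\theta_\xi$ is bounded in $W^{1,2}$. Integrating $|d\theta_\xi|^2$ by parts against a cutoff, we get $\|d\theta_\xi\|_{A_1}\to0$. Only indices with $d(\alpha),d(\beta)<d$ occur in \eqref{eq:MC}. By the choice of $d$ and \eqref{eq:small}, these $\theta_\alpha$ are uniformly independent on most of $A_1$. Therefore $\xi([X_\alpha,X_\beta])\to0$ for all $\alpha,\beta$.

Fix $\tilde x$ over $\{\rho=2\}$ with $d(\tilde x,\tilde p)\le C$, and let $F=\xi(\log\Phi)$. On a ball of fixed radius about $\tilde x$, the function $F$ is uniformly Lipschitz, and $dF=\theta_\xi+o(1)$ by \eqref{eq:dy}. By Lemma \ref{lem:std}(3) and the Poincar\'e inequality, its oscillation on some $B_{c_0}(\tilde x)$ tends to $0$. Also, $F(\gamma\tilde x)-F(\tilde x)=\xi(\log\gamma)+o(1)$ when $\log\gamma$ is bounded. So $\xi(\log\gamma)\to0$ uniformly over all $\gamma$ with $d(\tilde x,\gamma\tilde x)<c_0$.

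Let $k_0$ be a large fixed integer and $\gamma\in\Gamma(R/k_0)$. The points $\gamma^k\tilde x$, $0\le k\le k_0$, lie in a ball whose radius does not depend on $k_0$. By volume comparison, $d(\tilde x,\gamma^k\tilde x)<c_0$ for some $1\le k\le k_0$. Since $\log\gamma^k=k\log\gamma$, we conclude that $\xi\to0$ on $\log\Gamma(R/k_0)$, and hence on $K_{R/k_0}$. This body contains $cK_R$, which contradicts $|\xi|=1$.
\end{proof}

In the original units, the averaged Gram form is $R^{-2}\bar G$. Let $Q_d(r)$ be its determinant on $\vv_d$, computed in a basis that does not depend on $j$, and let $Q_0=1$. We define $J_d=(Q_{d-1}/Q_d)^{1/2}$. Lemma \ref{lem:nondeg} gives
\begin{equation}\label{eq:J}
J_d\asymp R^{r_d}/|K_R^d|\quad\text{on }[1/2,8].
\end{equation}
The next lemma says that $J_d$ is almost independent of the scale used to define it.

\begin{lem}\label{lem:match}
Let $\hat J_d$ be the function constructed at scale $j+1$, written in the coordinate $r$ of scale $j$. Then
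$$\int_2^4|\log J_d-\log\hat J_d|\,dr\le C\sqrt{\epsilon_{j+1}}.$$
\end{lem}

\begin{proof}
Write $\epsilon=\epsilon_{j+1}$, so that $\epsilon_j\le2\epsilon$. The norms $|\cdot|_R$ and $|\cdot|_{2R}$ are comparable. The map $h=\Phi^{-1}\hat\Phi$ descends to $\{1<\rho<8\}$, the function $z=\log h$ is bounded, and
$$h^{-1}dh=\hat\theta-\Ad(h^{-1})\theta.$$
By \eqref{eq:dy}, $dz$ is a combination of the components of $\theta$ and $\hat\theta$ with coefficients polynomial in $z$. Hence $|\nabla z|+|\Delta z|\le C$, and $\|\langle\nabla z,\nabla\rho\rangle\|\le C\epsilon$ by \eqref{eq:small}. Let $\psi$ be a cutoff equal to $1$ on $[2,4]$, and $\varphi=\psi(\rho)W(\rho)$. For each component of $z$, Lemma \ref{lem:avg} gives
$$\int\varphi|\nabla z|^2=-\int(z-\bar z(\rho))\dv(\varphi\nabla z)+\int\varphi\,\bar z'(\rho)\langle\nabla\rho,\nabla z\rangle\le C\epsilon.$$
Thus $\|\hat\theta-\Ad(h^{-1})\theta\|\le C\sqrt\epsilon$ on $\{2\le\rho\le4\}$. The map $\Ad(h^{-1})$ acts on $\vv_d$ with determinant $1$. So the pointwise Gram determinants of $\theta$ and $\hat\theta$ on $\vv_d$ differ by at most $C\sqrt\epsilon$ in $L^2$. We conclude by \eqref{eq:small} and Lemma \ref{lem:nondeg}.
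\end{proof}

\section{Orbit growth and the dimension bound}

We fix weights $t_1,\dots,t_s\ge0$. At scale $j$, apply the Gram--Schmidt process for $\bar G(\rho)$ to $\theta_1,\dots,\theta_b$. This produces bounded $1$-forms $e_1,\dots,e_b$ on $A_1$. By \eqref{eq:a} and \eqref{eq:small}, the forms $d\rho,e_1,\dots,e_b$ are orthonormal up to an error $C\epsilon_j$ in $L^2$. We define the symmetric tensors
$$\Lambda=\rho\Hess\rho,\qquad P=d\rho\otimes d\rho+\sum_\alpha t_{d(\alpha)}\,e_\alpha\otimes e_\alpha,\qquad\Lambda_0=\tfrac12(g-P).$$

Let $\chi$ be smooth, equal to $1$ on $(-\infty,1]$, strictly decreasing on $[1,2]$, and $0$ on $[2,\infty)$. Put $\phi(r)=\chi(r/2)-\chi(r)$. This function is positive exactly on $(1,4)$, its dyadic rescalings sum to $1$, and $\int\phi\,dr/r=\log2$. The \emph{deficit} at scale $j$ is
$$\delta_j=\int\phi(\rho)\,|\Lambda-\Lambda_0|^2\,\frac{d\mu}\rho\le C.$$
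Both main theorems follow from the next inequality.

\begin{prop}\label{prop:main}
There are $j_0$ and $C$ such that for all $k>j_0$ and $R=2^k$,
$$\sum_dt_d\log|K_R^d|+\frac12\sum_{j=j_0}^{k-1}\delta_j\le\frac14\Big(n-1+\sum_dr_d(t_d^2+2t_d)\Big)\log R+C.$$
\end{prop}

We first treat one scale. Define, at scale $j$,
$$Y_j=-\sum_dt_d\int\chi'\log J_d\,dr,\qquad m_j=-\int\chi'\,rm\,dr\in[0,n].$$

\begin{lem}\label{lem:one}
Let $c_*=\frac14\big(1-n+\sum_dr_d(2t_d-t_d^2)\big)$. For large $j$,
$$\delta_j+c_*\log2\le(Y_{j+1}-Y_j)+(m_j-m_{j+1})+C\sqrt{\epsilon_{j+1}}.$$
\end{lem}

\begin{proof}
Take $\psi=r\phi$ in \eqref{eq:riccati}. Since $\int\phi m\,dr=\int\phi(\rho)\tr\Lambda\,d\mu/\rho$, we obtain
$$\int\phi(\rho)\big(|\Lambda|^2-\tr\Lambda\big)\frac{d\mu}\rho\le\int\phi'rm\,dr=m_j-m_{j+1}.$$
Pointwise, we have the identity
$$|\Lambda|^2-\tr\Lambda=|\Lambda-\Lambda_0|^2-\langle\Lambda,P\rangle+\tfrac14\big(2\tr P-|P|^2-n\big).$$
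By almost orthonormality and \eqref{eq:a}, the last term integrates to $c_*\log2+O(\epsilon_j)$.

It remains to integrate $\langle\Lambda,P\rangle$. The radial part vanishes:
$$\int\phi(\rho)\Hess\rho(\nabla\rho,\nabla\rho)\,d\mu=-\frac12\int\phi'(\rho)\,a^4\,d\mu=0.$$
For the other parts, apply Lemma \ref{lem:var} with $\psi$ equal to $\phi$ times an entry of $(\bar G|_{\vv_d})^{-1}$. By Lemma \ref{lem:nondeg}, these functions are bounded in $W^{1,2}$. Summing over the entries,
$$\int\phi(\rho)\sum_{d(\alpha)\le d}\Hess\rho(e_\alpha,e_\alpha)\,d\mu=-\frac12\int\phi\,(\log Q_d)'\,dr+O(\epsilon_j).$$
Therefore
$$\int\phi(\rho)\langle\Lambda,P\rangle\frac{d\mu}\rho=-\sum_dt_d\int\phi'\log J_d\,dr+O(\epsilon_j).$$
By Lemma \ref{lem:match}, this equals $Y_{j+1}-Y_j+O(\sqrt{\epsilon_{j+1}})$.
\end{proof}

The sequence $\sqrt{\epsilon_j}$ need not be summable. The next lemma shows that it decays wherever the deficits are small. The reason is that level sets then expand at most like $\sqrt\rho$.

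\begin{lem}\label{lem:decay}
There are an integer $L$ and $\delta_*>0$ with the following property. If $j$ is large and $\delta_i\le\delta_*$ for all $|i-j|\le2L$, then
$$\epsilon_j\le\tfrac1{16}(\epsilon_{j-L}+\epsilon_{j+L}).$$
\end{lem}

\begin{proof}
Let $L\ge L_0+4$. We work at scale $j-L$, and put $T=2^{L+L_0}$ and $\epsilon=\epsilon_{j+L}$. Constants written $C_L$ may depend on $L$, while $C$ does not. We have $\epsilon_i\le C_L\epsilon$ for $j-2L\le i\le j+L$.

Let $\mathcal E$ be the sum of $|\Lambda(\nabla\rho,\cdot)|$ and the positive part of the largest eigenvalue of $\Lambda-\frac12(g-d\rho\otimes d\rho)$. At each scale $i$, we have $\Lambda_0\le\frac12(g-d\rho\otimes d\rho)$ because $t_d\ge0$, and $\|\Lambda_0(\nabla\rho,\cdot)\|\le C\epsilon_i$. Hence
$$\eta:=\|\mathcal E\|_{\{1/4\le\rho\le4T\}}\le C_L(\sqrt{\delta_*}+\epsilon).$$
Since $\nabla a^2=2\Lambda(\nabla\rho,\cdot)/\rho$, Lemma \ref{lem:avg} gives
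\begin{equation}\label{eq:a2}
\|a^2-1\|_{\{1/2\le\rho\le2T\}}\le C_L\,\epsilon\eta.
\end{equation}

Put $\sigma=2\sqrt\rho$ and $Z=\sqrt\rho\,\nabla\rho$. The flow of $Z$ preserves the measure $\hat\mu=\mu/\sqrt\rho$, and
$$Z\sigma=a^2,\qquad\nabla Z=\rho^{-1/2}\big(\Lambda+\tfrac12d\rho\otimes d\rho\big)\le\frac{1+2\mathcal E}\sigma\,g.$$

Let $x_*,z_*$ lie on one level set $\{\rho=r\}$ with $1\le r\le T$. Put $B=B_\epsilon(x_*)$ and $B'=B_\epsilon(z_*)$. The ball $B_{C_L\epsilon}(x_*)$ contains the slab $\{|\rho-r|\le\epsilon\}$, which has $\mu$-measure at least $c\epsilon$. By volume doubling, $\hat\mu(B)\ge\epsilon/C_L$, and likewise for $B'$.

Let $x_\tau$ be the trajectory of $x$ under $-Z$. For $0\le\tau\le\tau_1=2\sqrt r-2$, put
$$\sigma_\tau=2\sqrt r-\tau,\qquad S_\tau=\{|\sigma-\sigma_\tau|\le C_1\epsilon\}.$$
Here $C_1$ is independent of $L$ and is chosen so that $|\sigma-\sigma_0|\le(C_1-1)\epsilon$ on $B\cup B'$. Let $\tau(x)\le\tau_1$ be the last time up to which $x_\tau$ stays in $S_\tau$. Each point of $M$ belongs to $S_\tau$ for a time at most $C\epsilon$. By the invariance of $\hat\mu$ and \eqref{eq:a2},
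$$\int_{B\cup B'}\int_0^{\tau(x)}|1-a^2|(x_\tau)\,d\tau\,d\hat\mu\le\int_0^{\tau_1}\int_{S_\tau}|1-a^2|\,d\hat\mu\,d\tau\le C_L\epsilon^2\eta.$$
The derivative of $\sigma(x_\tau)-\sigma_\tau$ is $1-a^2$. So if $\tau(x)<\tau_1$, then $\int_0^{\tau(x)}|1-a^2|\,d\tau\ge\epsilon$. Such points form a fraction at most $C_L\eta$ of $B$, and of $B'$.

By \eqref{eq:thin}, $S_\tau$ lies in a ball of radius $C_L\epsilon$ and measure at most $C_L\epsilon$. Each point lies in the double of this ball for a time at most $C_L\epsilon$. The segment inequality and the invariance of $\hat\mu$ give
$$\int_{B\times B'}\int_0^{\min\{\tau(x),\tau(z)\}}\int_{[x_\tau,z_\tau]}\mathcal E\le\int_0^{\tau_1}\int_{S_\tau\times S_\tau}\int_{[x,z]}\mathcal E\le C_L\epsilon^3\eta.$$
Hence, if $\eta$ is small, there are $x\in B$ and $z\in B'$ with $\tau(x)=\tau(z)=\tau_1$ and
$$\int_0^{\tau_1}\int_{[x_\tau,z_\tau]}\mathcal E\le C_L\epsilon\eta.$$
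We may also assume that $[x_\tau,z_\tau]$ is unique for almost every $\tau$. The distance $f(\tau)=d(x_\tau,z_\tau)$ is at most $C_L\epsilon$, so $\sigma=\sigma_\tau+O(C_L\epsilon)$ on this segment. The first variation formula and the bound on $\nabla Z$ yield
$$\Big(\frac f{\sigma_\tau}\Big)'\ge-C_L\epsilon^2-C\int_{[x_\tau,z_\tau]}\mathcal E.$$
At time $\tau_1$ both points have $|\rho-1|\le C\epsilon$, so $f(\tau_1)\le C(\epsilon+\epsilon_{j-L})$ by \eqref{eq:thin}. If $\delta_*$ is small and $j$ is large, depending on $L$, then integration gives
$$d(x_*,z_*)\le f(0)+2\epsilon\le C\sqrt T\,(\epsilon_{j-L}+\epsilon).$$
The level sets with $r\le1$ have diameter at most $\epsilon_{j-L}$. Thus
$$\epsilon_j=2^{-L}\sup_{r\le T}\diam\{\rho=r\}\le C2^{-L/2}(\epsilon_{j-L}+\epsilon_{j+L}).$$
It remains to choose $L$ large, and then $\delta_*$ small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
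Call $j$ \emph{bad} if $\delta_i>\delta_*$ for some $|i-j|\le2L$. Since the deficits are bounded, the number of bad indices in $[j_0,k]$ is at most $C+C\sum_{j=j_0}^{k-1}\delta_j$. For the other indices, Lemma \ref{lem:decay} gives $\sqrt{\epsilon_j}\le\frac14(\sqrt{\epsilon_{j-L}}+\sqrt{\epsilon_{j+L}})$. Summing, we obtain
$$\sum_{j=j_0}^k\sqrt{\epsilon_j}\le C+2\sum_{j\le k\text{ bad}}\sqrt{\epsilon_j}.$$
Because $\epsilon_j\to0$, for every $\eta>0$ the right side is at most $C_\eta+\eta\sum_{j=j_0}^{k-1}\delta_j$. We sum Lemma \ref{lem:one} over $j_0\le j<k$ and choose $\eta$ small. This yields
$$\frac12\sum_{j=j_0}^{k-1}\delta_j+c_*\log R\le Y_k+C.$$
By \eqref{eq:J}, $Y_k=\sum_dt_d(r_d\log R-\log|K_R^d|)+O(1)$. The proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(1)]
We may assume $b\ge1$ and pass to the finite cover of Lemma \ref{lem:cover}. If this cover is $\mathbb R\times K$, then $\#\Gamma(R)\le CR^b$ and $b\le n-1$ by \cite{CG71}, so the bound holds. Otherwise, take all $t_d$ equal to $t=\sqrt{(n-1)/b}$ in Proposition \ref{prop:main}. Together with Lemma \ref{lem:body}(3), this gives, for large dyadic $R$,
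$$\log\#\Gamma(R)\le\Big(\frac{n-1}{4t}+\frac{b(t+2)}4\Big)\log R+C=l(b,n)\log R+C.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}(1)]
The number $\nu$ is a linear combination of the dimensions $\dim\nn_d$ with positive coefficients. So it is unchanged on passing to a subgroup of finite index, and does not increase on passing to any subgroup. The fundamental group of $\mathbb R\times K$ is virtually abelian \cite{CG71}. By Lemma \ref{lem:cover}, we may therefore assume that $\pi_1(M)=\Gamma$.

Take $t_d=2d-1$. Since $4d\,t_d-t_d^2-2t_d=(2d-1)^2$, Proposition \ref{prop:main} becomes
\begin{equation}\label{eq:crit}
\sum_d(2d-1)\log\frac{|K_R^d|}{R^{dr_d}}+\frac12\sum_{j=j_0}^{k-1}\delta_j\le\frac{n-1-\nu(\Gamma)}4\log R+C.
\end{equation}
By Lemma \ref{lem:body}(2), each term of the first sum is bounded below. Hence $n\ge\nu(\Gamma)+1$.

Suppose that $n=\nu(\Gamma)+1$. Then \eqref{eq:crit} shows that $\delta_j\to0$ and $|K_R^2|\le CR^{2r_2}$. Since $K_R^2$ is convex and contains $cR^2U_2$, it follows that $K_R^2\subseteq CR^2U_2$. Choose $\gamma,\gamma'\in\Gamma$ with $[\log\gamma,\log\gamma']\notin\nn_3$. The vectors $R\log\gamma$ and $R\log\gamma'$ are bounded for $|\cdot|_R$, and their bracket has norm at least $c$ in $\nn/\nn_3$. So at each large scale $j$ there is a unit covector $\xi\in\vv_2$ with
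$$d\theta_\xi=\sum_{d(\alpha)=d(\beta)=1,\ \alpha<\beta}c_{\alpha\beta}\,\theta_\alpha\wedge\theta_\beta,\qquad c\le\max|c_{\alpha\beta}|\le C.$$
Fix a nonzero cutoff $\psi\ge0$ supported in $(1,4)$. By Lemma \ref{lem:nondeg} and \eqref{eq:small},
\begin{equation}\label{eq:lower}
\int\psi(\rho)|d\theta_\xi|^2\,d\mu\ge c.
\end{equation}

Now let $d(\alpha)=1$. Since $t_1=1$, almost orthonormality gives $\|\Lambda_0(\theta_\alpha,\theta_\alpha)\|\le C\epsilon_j$. As $\delta_j\to0$, Lemma \ref{lem:var} shows that $\bar G'_{\alpha\alpha}\to0$ weakly in $L^2(1,4)$. So there are constants $\lambda_j$ with $\||\theta_\alpha|^2-\lambda_j\|_{A_0}\to0$. The form $\theta_\alpha$ is closed and coclosed. For any cutoff $\psi_1\ge0$ supported in $(1,4)$, Bochner's formula gives
$$\int\psi_1(\rho)|\nabla\theta_\alpha|^2\,d\vol\le\frac12\int\big(|\theta_\alpha|^2-\lambda_j\big)\,\Delta\psi_1(\rho)\,d\vol.$$
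Since $\Delta\psi_1(\rho)$ is bounded, $\|\nabla\theta_\alpha\|\to0$ on the support of $\psi(\rho)$.

Finally, we integrate by parts in \eqref{eq:lower}, moving $d$ off one factor $\theta_\xi$. The derivative falls either on some $\theta_\alpha$ with $d(\alpha)=1$, or on $\psi(\rho)W(\rho)$, in which case a factor $\zeta_\alpha$ appears. Thus
$$\int\psi(\rho)|d\theta_\xi|^2\,d\mu\le C\sum_{d(\alpha)=1}\big(\|\nabla\theta_\alpha\|+\|\zeta_\alpha\|\big)\longrightarrow0,$$
where the norms are taken over the support of $\psi(\rho)$. This contradicts \eqref{eq:lower}. Hence $n\ge\nu(\Gamma)+2$.
\end{proof}

\section{Examples}

The examples use the ansatz of Nabonnand \cite{Nab} and Wei \cite{Wei}, with the warping functions of \cite{PW}. For the Heisenberg group and $n=13$, such an example is given in \cite{NPZ26}. Only the choice of exponents is new.

Fix an inner product on $\nn$. Let $\mathfrak a_d$ be the orthogonal complement of $\nn_{d+1}$ in $\nn_d$, and let $g_d$ be the inner product on $\mathfrak a_d$. Put $q=n-1-b$ and $w=\sqrt{1+r^2}$. On $M=\mathbb R^{q+1}\times(\Gamma\backslash N)$, consider the complete smooth metric
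$$g=dr^2+f^2ds_q^2+g_r,\qquad g_r=\sum_dh_d^2\,g_d,$$
where $g_r$ is left-invariant,
$$f=rw^{-1/2},\qquad h_d=\varepsilon^{d-1}w^{-\beta_d},\qquad\beta_d\ge0.$$
The distance spheres have diameter $O(\sqrt r)$. Suppose that
\begin{equation}\label{eq:cond}
q\ge4,\qquad\sum_dr_d\,\beta_d(\beta_d+1)\le q/4.
\end{equation}
Then $\beta_*=\sum_dr_d\beta_d<q/4$, so $q/2-1-\beta_*>0$. A direct computation gives
$$\Ric(\partial_r,\partial_r)=w^{-4}\Big(\frac q4(r^2+6)-\sum_dr_d\beta_d\big((\beta_d+1)r^2-1\big)\Big)>0.$$
The Ricci curvature along $S^q$ is positive, because $f''<0$, $0<f'<1$ and $h_d'\le0$ for $r>0$. Along $\Gamma\backslash N$, the Ricci tensor is $\Ric_{g_r}$ plus the tensor that equals
\begin{equation}\label{eq:tang}
\beta_d\,w^{-4}\big(1+q+(q/2-1-\beta_*)r^2\big)\,g_r\ge c\beta_d\,w^{-2}g_r
\end{equation}
on $\mathfrak a_d$. The only possible mixed term is $\Ric(\partial_r,X)=\tr(S\circ\mathrm{ad}_X)$, where $S$ is the shape operator of $\Gamma\backslash N$. It vanishes, since $S$ is scalar on each $\mathfrak a_d$ and $\mathrm{ad}_X$ maps $\mathfrak a_d$ into $\nn_{d+1}$.

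\begin{proof}[Proof of Theorem \ref{thm:A}(2)]
The inequality $n\ge\nu(\Gamma)+2$ says that $q\ge1+4\sum_dd(d-1)r_d$. So \eqref{eq:cond} holds with $\beta_d=d(1+\delta)-1$ for a small $\delta>0$. A bracket $[\mathfrak a_i,\mathfrak a_j]$ has components only in $\mathfrak a_k$ with $k\ge i+j$. For such indices and $\varepsilon\le1$, we have $h_k/(h_ih_j)\le\varepsilon/w$. Hence the structure constants in a $g_r$-orthonormal frame are at most $C\varepsilon/w$, and $|\Ric_{g_r}|\le C\varepsilon^2w^{-2}$. For small $\varepsilon$, this is dominated by \eqref{eq:tang}, so $\Ric>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}(2)]
Take $\Gamma=\mathbb Z^b$ and $\beta_1=\beta=l/b-1\ge0$. The assumptions $n\ge b+5$ and $l\le l(b,n)$ are exactly \eqref{eq:cond}, so $\Ric\ge0$. Let $p$ lie at $r=0$, and let $|\gamma|$ be the Euclidean norm of $\gamma\in\mathbb Z^b$. A loop in the class $\gamma$ with maximal radius $r$ has length at least $\max\{2r,|\gamma|h_1(r)\}$, and there is one of length $2r+|\gamma|h_1(r)$. Hence $d(\tilde p,\gamma\tilde p)\asymp|\gamma|^{1/(1+\beta)}$, and $\#\Gamma(R)\asymp R^{b(1+\beta)}=R^l$.
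\end{proof}

\end{document}
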